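\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Jj}{\mathcal{J}}
\newcommand{\Ll}{\mathcal{L}}

\title{Mapping classes and automorphisms of real K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

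\begin{document}

\maketitle

\begin{abstract}
We determine the closed orientable surfaces that admit a real algebraic model on which every mapping class is represented by an automorphism: they are exactly the surfaces of genus at most nine.

For each $2\leq g\leq 9$ we construct a real projective K3 surface, with connected real locus of genus $g$, whose group of biregular automorphisms surjects onto the extended mapping class group of the real locus. For $g\geq 10$ no real surface has this property, even if birational diffeomorphisms are allowed. On the K3 surfaces with a real component of genus ten, the obstruction is an invariant $3$-spin structure.
\end{abstract}

\centerline{\small{AMS Classification 2020: 14J28, 14J50, 14P25, 57K20}}

\tableofcontents

\section{Introduction}

A basic problem of real algebraic geometry is to decide how much of the topology of a manifold can be made algebraic. This article concerns the isotopy classes of diffeomorphisms of surfaces.

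By a \emph{real surface} we mean a connected smooth complex projective surface $X$ with an antiholomorphic involution $c$, whose fixed locus is denoted by $X(\RR)$. The group $\Aut(X)$ consists of the biregular automorphisms commuting with $c$. It is contained in the group of \emph{birational diffeomorphisms}, the real birational self-maps which are regular at all real points, as are their inverses. When $X(\RR)$ is connected, both groups map to the extended mapping class group $\Mod^{\pm}(X(\RR))$, the group of isotopy classes of all diffeomorphisms.

Koll\'ar and Mangolte \cite{KM} proved that the birational diffeomorphisms of a real rational surface are dense in the diffeomorphism group, and in particular represent all mapping classes. This covers the sphere, the torus and the non-orientable surfaces. They also showed that density fails for the remaining surfaces, the orientable ones of genus $g\geq 2$. For K3 surfaces, however, their obstruction is an invariant area form, which puts no restriction on isotopy classes. So the realization problem for mapping classes was left undecided for $g\geq 2$. Later work includes the study of the dynamics of real automorphisms by Moncet \cite{Moncet}, and the determination of the mapping classes of particular automorphisms by Kim \cite{Kim}, on rational surfaces, and by Cohen \cite{Cohen}, on a K3 surface whose real locus is a sphere with marked points. The closest work to ours is that of Finashin and Kharlamov \cite{FK}, who describe the image of the real Mordell--Weil group of a rational elliptic surface in the mapping class group of the real locus. To our knowledge, no real surface realizing the whole mapping class group was known for any $g\geq 2$.

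\

In this article we solve the problem in every genus. For $2\leq g\leq 9$ there is a real K3 surface $X$ such that $X(\RR)$ is connected of genus $g$ and $\Aut(X)\to\Mod^\pm(X(\RR))$ is surjective [Theorem \ref{tm existence}]. Thus a single surface realizes all pseudo-Anosov classes and the whole Torelli group. For $g\geq 10$ surjectivity is impossible on any real surface [Theorem \ref{tm obstruction}], although real K3 surfaces with a real locus of genus ten do exist.
\[
\begin{tabular}{|c|l|}
\hline
Genus & Mapping classes represented by automorphisms \\
\hline
$g\leq 9$ & all of them, on a suitable real surface \\
\hline
$g=10$ & none is pseudo-Anosov, or the orientation preserving ones fix a $3$-spin structure \\
\hline
$g\geq 11$ & none is pseudo-Anosov \\
\hline
\end{tabular}
\]

In Section \ref{sc translations} we study continuous fibrewise translations of a real genus one fibration. This is an equivariant version of the smooth Mordell--Weil group of Farb and Looijenga \cite{FL}, and the translations of the real locus appear already in \cite{FK}. For the fibrations that we call necklaces, the translations together with one more Dehn twist generate the mapping class group [Proposition \ref{pr generation}]. We construct necklaces for which every translation of the real locus extends to the complex surface [Proposition \ref{pr family}]. In Section \ref{sc realization} we obtain the extra twist from an involution given by the Torelli theorem. We then choose the period so that all the translations of the real locus become algebraic at once, up to isotopy. The obstructions are proved in Section \ref{sc obstructions}.

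\section{Preliminaries}

\subsection{Real K3 surfaces}\label{sc real K3}

We refer to \cite{Huybrechts} for K3 surfaces and to \cite{DIK} for their real structures. A real K3 surface $(X,c)$ is not assumed to be projective unless we say so. Set
\[
T=\{v\in H^2(X,\ZZ)\mid c^*v=v\},\qquad S=\{v\in H^2(X,\ZZ)\mid c^*v=-v\}.
\]
The class of a real curve lies in $S$, and we denote a curve and its class by the same letter. The holomorphic $2$-form $\sigma$ can be normalized so that $c^*\sigma=\overline{\sigma}$. Then it restricts to an area form on $X(\RR)$, and its class is
\[
\sigma=\sigma_++i\sigma_-,\qquad \sigma_+\in T\otimes\RR,\quad \sigma_-\in S\otimes\RR,\quad \sigma_+^2=\sigma_-^2>0 .
\]
By the local Torelli theorem, the small real deformations of $X$ are parametrized by the rays of $\sigma_+$ and $\sigma_-$, which can be varied independently. Along such a deformation we identify the cohomology lattices, and also the real loci up to isotopy.

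\begin{theorem}[Torelli theorem; \cite{Huybrechts}, Chapters 7 and 15]\label{tm Torelli}
A Hodge isometry of $H^2(X,\ZZ)$ which fixes an ample class is induced by a holomorphic automorphism. An automorphism acting trivially on $H^2(X,\ZZ)$ is the identity.
\end{theorem}

In particular, an automorphism commutes with $c$ as soon as it does so in cohomology.

\subsection{The classification of Kharlamov and Nikulin}

A lattice $N$ is \emph{$2$-elementary of length $\ell$} if $N^*/N\simeq(\ZZ/2)^\ell$. We write $U$ for the hyperbolic plane and $\Sigma_g$ for the closed orientable surface of genus $g$.

\begin{theorem}[\cite{Kharlamov}; \cite{Nikulin}, Section 3.10]\label{tm Nikulin}
Let $X$ be a real K3 surface with $X(\RR)\neq\emptyset$. The lattices $T$ and $S$ are even and $2$-elementary of the same length $\ell$, and they have respectively one and two positive directions. One has
\[
\chi(X(\RR))=2\rk T-20,\qquad \dim H_*(X(\RR),\ZZ/2)=24-2\ell .
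\]
If $X(\RR)$ has a component of genus at least $10$, then $X(\RR)$ is $\Sigma_{10}$ or $\Sigma_{10}\sqcup\Sigma_0$.
\end{theorem}

\begin{lemma}\label{lm U}
Let $2\leq g\leq 9$. An even $2$-elementary lattice of signature $(1,7+g)$ and length $10-g$ has an orthogonal summand $U$.
\end{lemma}

\begin{proof}
An even indefinite lattice has such a summand if its rank exceeds the number of generators of its discriminant group by at least $3$ \cite[Corollary 1.13.5]{Nikulin}. This settles $g\geq 3$. For $g=2$ the lattice is $U\oplus E_8(-2)$ or $U\oplus\langle-2\rangle^8$, because an even indefinite $2$-elementary lattice is determined by its signature, its length and its parity invariant $\delta\in\{0,1\}$ \cite[Theorem 3.6.2]{Nikulin}.
\end{proof}

\subsection{Mapping class groups}\label{sc mcg}

We denote by $\Mod(\Sigma)\subset\Mod^\pm(\Sigma)$ the subgroup of orientation preserving classes, and by $D_\gamma$ the Dehn twist about a simple closed curve $\gamma$. Isotopy classes of homeomorphisms and of diffeomorphisms are the same. We use the following facts, for which \cite{FM} is a general reference.

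\begin{itemize}
\item[(M1)] One has $fD_\gamma f^{-1}=D_{f(\gamma)}^{\pm1}$. If $\gamma$ and $\gamma'$ meet once, then $D_{\gamma'}^{\pm1}(\gamma)=D_\gamma^{\mp1}(\gamma')$.
\item[(M2)] Let $W$ be a torus with $n\geq 2$ boundary components. Take $n$ disjoint meridians, with one boundary component between any two consecutive ones, and a longitude meeting each meridian once. The twists about these curves and about the boundary components generate $\Mod(W)$ \cite{Gervais}.
\item[(M3)] Let $B\subset\Sigma_g$ be a union of disjoint simple closed curves with connected complement. Then $\Mod(\Sigma_g)$ is generated by twists about curves meeting $B$ at most once. Indeed, one can take the components of $B$ among the $g$ meridians of Lickorish's generating system \cite{Lickorish}.
\end{itemize}

A \emph{$3$-spin structure} on an oriented surface is an isomorphism class of pairs consisting of a complex line bundle and an isomorphism of its cube with the cotangent bundle. It defines a winding number $\phi(\gamma)\in\ZZ/3$ for oriented simple closed curves. One has $\phi(D_\gamma(\gamma'))=\phi(\gamma')\pm(\gamma\cdot\gamma')\phi(\gamma)$, and the sum of $\phi$ over the boundary of a pair of pants is $\pm1$ \cite{HJ}. If $g\geq2$, some non-separating curve therefore has $\phi(\gamma)\neq0$, and $D_\gamma$ changes $\phi$. Hence:
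\begin{itemize}
\item[(M4)] For $g\geq 2$, no $3$-spin structure is invariant under $\Mod(\Sigma_g)$.
\end{itemize}

\section{Translations of real genus one fibrations}\label{sc translations}

\subsection{Continuous translations}

Let $X$ be a real K3 surface and $\pi:X\to\PP^1$ a genus one fibration with $24$ irreducible nodal fibres, which is real for the standard conjugation of $\PP^1$. Let $e\in S$ be the class of a fibre. We do not assume that $\pi$ has a holomorphic section, but we assume that some class $s\in S$ satisfies $s\cdot e=1$. Set
\[
L:=(S\cap e^\perp)/\ZZ e .
\]

We recall some standard facts \cite[Section V.9]{BHPV}, \cite[Chapter 1]{FrM}. The groups $\Pic^0(X_t)$ form a family of complex Lie groups $J\to\PP^1$. It acts holomorphically on $X$ by translations, simply transitively on the smooth locus of each fibre. If $\Jj$ is its sheaf of holomorphic sections, there is an exact sequence
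\begin{equation}\label{eq exp}
0\longrightarrow\Lambda\longrightarrow\Ll\stackrel{\exp}{\longrightarrow}\Jj\longrightarrow0,
\end{equation}
where $\Lambda=R^1\pi_*(2\pi i\ZZ)$ and $\Ll=R^1\pi_*\mathcal O_X\simeq\mathcal O(-2)$. One has $H^0(\PP^1,\Lambda)=0$ and $H^1(\PP^1,\Lambda)=e^\perp/\ZZ e$. The kernel of $H^1(\PP^1,\Lambda)\to H^1(\PP^1,\Ll)=H^2(X,\mathcal O_X)$ consists of the classes orthogonal to $\sigma$.

The group $G=\ZZ/2$ acts on all these objects by conjugation. Its action on $e^\perp/\ZZ e$ is $-c^*$. Since $\langle e,s\rangle\subset S$ is unimodular, the invariant part is $L$.

Let $\Theta$ be the group of continuous sections of $J(\RR)\to\PP^1(\RR)$, modulo the exponentials of continuous real sections of $\Ll$. Translation by a continuous section is a homeomorphism of $X(\RR)$, and translation by an exponential is isotopic to the identity. So we have a homomorphism
\[
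\rho:\Theta\longrightarrow\Mod^\pm(X(\RR)).
\]

The sequence \eqref{eq exp} stays exact if we replace $\Ll$ and $\Jj$ by the sheaves $\Ll^{\rm top}$ and $\Jj^{\rm top}$ of continuous sections. Now $\Ll^{\rm top}$ is a fine sheaf of real vector spaces, so it has no higher equivariant cohomology. Hence the group of $G$-equivariant continuous sections of $J$, modulo exponentials of equivariant sections, is
\[
H^1_G(\PP^1,\Lambda)=H^1(\PP^1,\Lambda)^G=L,
\]
where the first equality uses $H^0(\PP^1,\Lambda)=0$. In the same way $\Theta=H^1_G(\PP^1(\RR),\Lambda)$. Restriction of sections to $\PP^1(\RR)$ thus defines a homomorphism
\[
\tau:L\longrightarrow\Theta ,
\]
which depends only on the sheaf $\Lambda$ with its $G$-action.

\begin{lemma}\label{lm translations}
\begin{itemize}
\item[(1)] If $v\in L$ and $v\cdot\sigma_-=0$, then $\rho(\tau(v))$ is represented by an element of $\Aut(X)$.
\item[(2)] Let $\HH\subset\PP^1$ be the open upper half-plane. If the vanishing cycles of $\pi$ over $\HH$ generate the first integral homology group of a fibre, then $\tau$ is surjective.
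\end{itemize}
\end{lemma}

\begin{proof}
(1) Since $S\perp T$, we have $v\cdot\sigma=0$. By \eqref{eq exp}, $v$ is the class of a holomorphic section of $J$. This section is unique because $H^0(\PP^1,\Ll)=0$, so it is real. Translation by it is the required automorphism.

(2) Take a continuous section of $J(\RR)$. As $J\to\PP^1$ is a submersion, it extends to a neighbourhood of $\PP^1(\RR)$ in $\overline{\HH}$. The obstruction to extending this germ over $\overline\HH$ lies in
\[
H^1_c(\HH,\Jj^{\rm top})\simeq H^2_c(\HH,\Lambda).
\]
This is the group of coinvariants of the monodromy over $\HH$. By the Picard--Lefschetz formula, it is isomorphic to the quotient of the first homology of a fibre by the vanishing cycles, so it is zero. Finally, extend the section to the lower half-plane by conjugation.
\end{proof}

\subsection{Necklace fibrations}

Let $g\geq2$. We say that a fibration $\pi$ as above is a \emph{necklace of genus $g$} if all the fibres over $\PP^1(\RR)$ have real points, exactly $2g-2$ of them are singular, and their nodes have real branches.

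Then $\pi:X(\RR)\to\PP^1(\RR)$ is a circle-valued Morse function with $2g-2$ saddles and no other critical point. Since $X(\RR)$ is orientable, the number of components of the regular real fibres alternates between one and two. So $X(\RR)$ is connected of genus $g$. Going around $\PP^1(\RR)$, we meet the regular real fibres
\[
a_1,\quad b_1\sqcup b_1',\quad a_2,\quad b_2\sqcup b_2',\quad\dots,\quad a_{g-1},\quad b_{g-1}\sqcup b'_{g-1},
\]
which cut $X(\RR)$ into pairs of pants. Indices are taken modulo $g-1$.

We define some elements of $\Theta$. Let $\alpha_j$ (resp.\ $\beta_j$) be a section which vanishes outside a small interval around $\pi(a_j)$ (resp.\ $\pi(b_j)$), and winds once around the identity component of the fibre over that interval. Then
\begin{equation}\label{eq twists}
\rho(\alpha_j)=D_{a_j}^{\pm1},\qquad \rho(\beta_j)=D_{b_j}^{\pm1}D_{b_j'}^{\pm1}.
\end{equation}
Let $I_j$ be the closed interval between consecutive critical values which contains $\pi(b_j)$. Over its endpoints the fibre of $J(\RR)$ is $\RR^*$, and $J(\RR)$ has two connected components over $I_j$. Let $\varphi_j$ be a section with the following properties. Over $I_j$ it lies in the non-identity component. Near each endpoint it is the $2$-torsion section through $-1\in\RR^*$. On each side of $I_j$ it returns to zero along half a circle, and it vanishes elsewhere.

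\begin{lemma}\label{lm Theta}
The group $\Theta$ is generated by $2g-1$ elements. It has rank at most $2g-2$, and $\dim\Theta/p\Theta\leq 2g-2$ for every odd prime $p$.
\end{lemma}

\begin{proof}
After subtracting some of the $\varphi_j$, a section lies in the identity component of every fibre. Near the critical values it is then the exponential of a real section, so we may assume that it vanishes there. It is now determined in $\Theta$ by its winding numbers over the $2g-2$ regular intervals. Hence the $\alpha_j,\beta_j,\varphi_j$ generate $\Theta$. By construction,
\[
2\varphi_j=\pm\alpha_j\pm\alpha_{j+1}+n_j\beta_j
\]
for some $n_j\in\ZZ$. So the $\alpha_j$ and $\beta_j$ generate $\Theta\otimes\ZZ[\frac12]$, while $\alpha_1$, the $\beta_j$ and the $\varphi_j$ generate $\Theta$.
\end{proof}

By a \emph{section curve} we mean the image of a continuous section of $X(\RR)\to\PP^1(\RR)$ which avoids the critical points.

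\begin{proposition}\label{pr generation}
Let $\pi$ be a necklace and $\gamma$ a section curve. A subgroup $\Gamma\subset\Mod^\pm(X(\RR))$ which contains $\rho(\Theta)$ and $D_\gamma$ contains $\Mod(X(\RR))$.
\end{proposition}

\begin{proof}
Let $\Cc$ be the set of isotopy classes of curves whose twists belong to $\Gamma$. It is $\Gamma$-invariant, and it contains $\gamma$ and the $a_j$. Choose the labels so that $\gamma$ meets $b_j$ once and misses $b_j'$. By \eqref{eq twists} and (M1),
\[
\rho(\beta_j)(\gamma)=D_{b_j}^{\pm1}(\gamma)=D_\gamma^{\mp1}(b_j).
\]
Hence $b_j\in\Cc$, and then $b_j'\in\Cc$ by \eqref{eq twists}.

Let $W$ be the surface obtained by cutting along $B=b_1'\cup\dots\cup b_{g-1}'$. It is a torus with $2g-2$ boundary components. The meridians $a_j,b_j$ and the longitude $\gamma$ are as in (M2). So $\Gamma$ contains the image of $\Mod(W)$, and $\Cc$ contains every curve disjoint from $B$.

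The section curve $\rho(\varphi_j)(\gamma)$ belongs to $\Cc$, and it meets $B$ in exactly one point, which lies on $b_j'$. Any curve with this property gives an arc in $W$ joining the two copies of $b_j'$, whose endpoints can be fixed by an isotopy. By the classification of surfaces, $\Mod(W)$ acts transitively on such arcs. Therefore $\Cc$ contains every curve meeting $B$ once, and (M3) concludes the proof.
\end{proof}

\subsection{A concrete family}

From here until the end of Section \ref{sc realization}, we fix $2\leq g\leq 9$. We start from a quadratic base change of the universal elliptic curve with a point of order three, namely
\begin{equation}\label{eq F}
z^2=F(x,t):=x^3+\tfrac14(\eta x+1)^2,\qquad \eta=3-t^2 .
\end{equation}
The discriminant of $F$ with respect to $x$ is a positive multiple of
\[
\eta^3-27=-t^2(t^4-9t^2+27).
\]
The associated K3 surface has four non-real fibres of type $I_1$, a fibre $I_2$ at $t=0$ and a fibre $I_{18}$ at $t=\infty$. For real $t\neq0,\infty$ the discriminant is negative, so the real fibre is connected.

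\begin{lemma}\label{lm X1}
There is an arbitrarily small real deformation of the Weierstrass equation \eqref{eq F} whose minimal resolution $X_1$, with zero section $s$, has the following singular fibres:
\begin{itemize}
\item[(i)] near $t=0$, one real fibre $r+r'$ of type $I_2$, where $s\cdot r=1$, $r(\RR)$ is a circle and $r'(\RR)=\emptyset$;
\item[(ii)] near $t=\infty$, eighteen fibres of type $I_1$, of which $2g-2$ are real and have real branches at the node, the others forming $10-g$ conjugate pairs;
\item[(iii)] two further conjugate pairs of fibres of type $I_1$.
\end{itemize}
\end{lemma}

\begin{proof}
At $(x,t)=(-1,0)$, the polynomial $F$ has a non-degenerate critical point with critical value $0$ and quadratic part $-\frac34(x+1)^2-t^2$. This gives a node of the surface whose exceptional conic has no real point.

Near $t=\infty$, put $u=1/t$ and $\xi=u^4x$. Then
\[
u^{12}F=\xi^3+\tfrac14N^2,\qquad N=(3u^2-1)\xi+u^6 .
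\]
For $u=0$ this is $\xi^3+\frac14\xi^2$, so the node of the fibre has real branches. The critical point $\xi(u)$ near $0$ of this cubic satisfies $6\xi^2=(1-3u^2)N$. Hence $\xi(u)=u^6+\cdots$, the value of $N$ there is $O(u^{12})$, and the critical value is $u^{18}+\cdots$.

Let $m_0,\dots,m_{16}$ be the monomials
\[
t^{12},\ t^{11},\ \dots,\ t,\ 1,\ xt,\ x,\ x^2t,\ x^2 .
\]
Along $\xi=\xi(u)$, the function $u^{12}m_j$ vanishes to order exactly $j$, while $u^{12}(\eta x+1)=u^6N$ is $O(u^{18})$. For small $\lambda\in\RR^{17}$, set
\[
F_\lambda=F+\sum_{j=0}^{16}\lambda_jm_j+\mu(\lambda)(\eta x+1).
\]
Here $\mu$ is the real analytic function with $\mu(0)=0$ for which the critical value of $F_\lambda$ near $(-1,0)$ remains zero. It exists by the implicit function theorem, since $\eta x+1=-2$ at that point. The coefficients of $x^2,x,1$ in $F_\lambda$ have degrees at most $4,8,12$, so $z^2=F_\lambda$ is again the Weierstrass model of a K3 surface. It satisfies (i), with $r'$ the exceptional conic, and (iii).

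Near $u=0$, the discriminant of $u^{12}F_\lambda$ is a unit times its critical value near $\xi=0$. Write it as a unit times a Weierstrass polynomial $u^{18}+\sum_{j\leq17}p_j(\lambda)u^j$. The first order variation of a critical value is the value of the perturbation at the critical point. So the orders computed above show that $\lambda\mapsto(p_0,\dots,p_{16})$ has a triangular invertible differential at $0$. Translating $u$ to remove $p_{17}$ changes the other coefficients only to second order. Therefore, up to a translation, we obtain every real monic polynomial of degree $18$ close to $u^{18}$. Choosing one with simple roots, exactly $2g-2$ of them real, gives (ii).
\end{proof}

The map $X_1(\RR)\to\PP^1(\RR)$ has $2g-2$ saddles and no other critical point; note that $r(\RR)$ is one of its regular fibres. So $X_1(\RR)\simeq\Sigma_g$, and Theorem \ref{tm Nikulin} gives
\begin{equation}\label{eq ranks}
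\rk S=11+g,\qquad \ell=11-g,\qquad \rk L=9+g ,
\end{equation}
where $L$ is defined with $e=r+r'$.

Let $\Bb$ be a small ball, centred at $X_1$, in the space of real deformations with $\sigma_-\cdot e=0$. The pencil $|e|$ deforms over $\Bb$. Let $\Bb^+\subset\Bb$ be the half-ball $\sigma_-\cdot r>0$.

\begin{proposition}\label{pr family}
For every $X\in\Bb^+$, the fibration is a necklace of genus $g$ and $\tau:L\to\Theta$ is surjective. The subgroup $K=\ker\tau$ does not depend on $X\in\Bb^+$, and
\begin{itemize}
\item[(1)] $\rk K\geq2$;
\item[(2)] the image of $K$ in $L/pL$ has dimension at least $2$ for every odd prime $p$;
\item[(3)] the image of $K$ in $L/2L$ is non-zero.
\end{itemize}
\end{proposition}

\begin{proof}
On $X$ the class $r$ is not of type $(1,1)$, so the fibre $r+r'$ splits into two fibres of type $I_1$. A real fibre of type $I_1$ has a real singular point, whereas $\pi|_{X(\RR)}$ has no critical point near the regular fibre $r(\RR)$. So the two new fibres are non-real and conjugate, and $\pi$ is a necklace.

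We check the hypothesis of Lemma \ref{lm translations}(2) in the fibre $E$ over $t=1$. As $E(\RR)$ is connected, its class $a$ and a primitive $c$-anti-invariant class $v$ generate a $c$-stable subgroup $H_0\subset H_1(E,\ZZ)$ of index two. Join $t=1$ to small discs around $0$ and $\infty$ along the positive real axis.

The circle $r(\RR)$ separates the two points of $r\cap r'$ on $r$, so both vanishing cycles near $0$ are $\pm a$. The eighteen vanishing cycles near $\infty$ all come from one node with real branches, so they are $\pm v$. Each of the two discs contains a critical value in $\HH$; for the second one this is because $10-g\geq1$. Hence $a$ and $v$ are vanishing cycles over $\HH$.

Join $t=1$ to the two remaining critical values in $\HH$ by paths in $\HH$, and use the conjugate paths for their conjugates. The vanishing cycles are then $w_1,w_2,c_*w_1,c_*w_2$. Since $X$ is simply connected and $s\cdot e=1$, the $24$ vanishing cycles generate $H_1(E,\ZZ)$. As $H_0$ is $c$-stable, $w_1$ or $w_2$ lies outside $H_0$. Thus $a,v,w_1,w_2$ generate $H_1(E,\ZZ)$, and $\tau$ is surjective.

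When $X$ moves in the connected set $\Bb^+$, the critical values move by an equivariant isotopy of $\PP^1$, which carries along the $G$-sheaf $\Lambda$. So $K$ is constant. Finally $L/K\simeq\Theta$. By \eqref{eq ranks} and Lemma \ref{lm Theta}, the rank in (1) and the dimension in (2) are at least $11-g\geq 2$, and the dimension in (3) is at least $10-g\geq1$.
\end{proof}

\section{Realizing the mapping class group}\label{sc realization}

\subsection{An involution exchanging a fibre and a section}

We now deform $X_1$ inside $\Bb$ so that it acquires an involution exchanging $r$ and $s$. Consider the sublattice
\[
P=\langle e,s,r\rangle=\langle e,s\rangle\oplus\ZZ r'\simeq U\oplus\langle-2\rangle
\]
of $S$, and the classes
\[
d=r+s,\qquad H=3e+2s+r .
\]
The class $H$ is primitive in $P$, and
\[
d^2=-2,\quad d\cdot e=1,\qquad H^2=6,\quad H\cdot e=2,\quad H\cdot r=H\cdot s=0 .
\]

\begin{lemma}\label{lm splitting}
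One has an orthogonal decomposition $S=P\oplus M$. Moreover, there exist $f,h_0\in M$ with $f^2=0$, $f\cdot h_0=1$ and $h_0^2=2$, such that $K\not\subset 2L+\ZZ h_0$.
\end{lemma}

\begin{proof}
Since $X_1$ is simply connected and has real points, every class in $S$ is the first Chern class of a topological line bundle with an antilinear involution lifting $c$. Such a bundle has even degree on the conic $r'$, which has no real point. So $r'\cdot S\subset2\ZZ$, and $P$ is an orthogonal summand of $S$. Its complement $M$ is a direct summand of $L$. By \eqref{eq ranks}, $M$ has signature $(1,7+g)$ and length $10-g$.

By Lemma \ref{lm U}, $M$ has a summand $U$. Let $f,f'$ be its standard basis. For any $y\in M$ orthogonal to $U$, the class $h_0=f'+y+(1-\frac12y^2)f$ satisfies $f\cdot h_0=1$ and $h_0^2=2$. Taking $y=0$, or $y$ primitive, gives two distinct lines in $L/2L$. By Proposition \ref{pr family}(3), one of them does not contain the image of $K$.
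\end{proof}

Let $M'$ be the orthogonal complement of $\langle f,h_0\rangle$ in $M$. It is negative definite of rank $6+g\geq 8$. So it represents $-6$ over $\QQ$, and the rational points of the sphere $\{w\in M'\otimes\RR\mid w^2=-6\}$ are dense. Let $\sigma_-^1\in M\otimes\RR$ be the imaginary part of the period of $X_1$; its orthogonal complement meets this sphere. We choose $w\in M'\otimes\QQ$ such that
\begin{itemize}
\item $w^2=-6$ and $\sigma^1_-\cdot w$ is very small;
\item if $\rk K=2$, then $w-r\notin K\otimes\QQ$ in $L\otimes\QQ$.
\end{itemize}
The second condition only removes an affine subspace of dimension at most two. Next we take a large even integer $k$ with $kw\in2M'$, and set
\[
h=h_0+k(H+w)\in S .
\]
Then $h^2=2$, $h\cdot r=h\cdot s=0$ and $h\cdot e=2k$. The class $h-2kd$ is orthogonal to $e$, and its image in $L$ is
\[
m=h_0+k(w-r).
\]
It is primitive because $m\cdot f=1$, and $m\equiv h_0$ modulo $2L$. If $\rk K=2$, then $m\in K\otimes\QQ$ for at most one value of $k$, which we avoid. Together with Proposition \ref{pr family} and Lemma \ref{lm splitting}, this shows that the image $\overline K$ of $K$ in the free abelian group $A=L/\ZZ m$ satisfies
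\begin{equation}\label{eq Kbar}
\rk\overline K\geq2,\qquad \overline K\not\subset pA\quad\text{for every prime }p .
\end{equation}

\begin{proposition}\label{pr involution}
There is a surface $X_0\in\Bb$ with $\Pic(X_0)=P+\ZZ h$. It carries a real involution $\psi$ which exchanges the smooth rational curves $r$ and $s$, and acts on cohomology by
\begin{equation}\label{eq psi}
\psi^*(v)=-v+(v\cdot h)h-(v\cdot d)d .
\end{equation}
\end{proposition}

\begin{proof}
Since $h\cdot w=-6k$, the vector $\sigma^1_-+\varepsilon w$ is orthogonal to $P$ and to $h$ for
\[
\varepsilon=\frac{\sigma_-^1\cdot h_0}{6k}+\frac{\sigma_-^1\cdot w}{6}.
\]
This number is as small as we wish. Take $\sigma_-$ very general among the nearby vectors orthogonal to $P+\ZZ h$, and take $\sigma_+$ very general near that of $X_1$. This defines $X_0\in\Bb$. The class $n=h_0+kw$ is primitive in $M$, because $n\cdot f=1$. Hence
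\[
\Pic(X_0)=P+\ZZ h=P\oplus\ZZ n,\qquad h=kH+n,\qquad n^2=2-6k^2 .
\]
The curves $s,r,r'$ deform to smooth real rational curves on $X_0$. The effective divisor $H=4r+3r'+2s$ meets each of its components non-negatively, so it is nef.

We claim that $h\cdot C>0$ for every $(-2)$-curve $C\neq r,s$ on $X_0$. Write
\[
C=\alpha H+\nu+jn,
\]
where $j\in\ZZ$, $\alpha=\frac16\,C\cdot H\geq0$, and $\nu$ belongs to the dual of the lattice $\langle r,s\rangle\simeq A_2(-1)$. Note that $\nu=0$ or $\nu^2\leq-\frac23$. Suppose that
\[
h\cdot C=6k\alpha-j(6k^2-2)\leq0 .
\]
Then $j\geq0$. If $j=0$, then $\alpha=0$, so $C$ is a root of $\langle r,s\rangle$; being irreducible, it is $r$ or $s$. If $j\geq1$, then $0\leq\alpha\leq j(k-\frac1{3k})$, and since $k\geq2$ we obtain
\[
-2=C^2=6\alpha^2+\nu^2-j^2(6k^2-2)\leq\nu^2-j^2\Big(2-\frac{2}{3k^2}\Big)\leq\nu^2-\frac{11}{6}j^2 .
\]
This forces $j=1$ and $\nu=0$. Then $\alpha H\in P$, so $\alpha\in\ZZ$, and $C^2=-2$ reads $6\alpha^2=6k^2-4$. This is impossible, and the claim follows.

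As $h^2>0$ and $h\cdot H>0$, the class $h$ is nef and big, and $r,s$ are the only curves orthogonal to it. Since $d\cdot r=d\cdot s=-1$, the class $qh-d$ is ample for large $q$.

Formula \eqref{eq psi} defines an integral isometry, equal to $+1$ on $\langle h,d\rangle$ and to $-1$ on its orthogonal complement. It sends $\sigma$ to $-\sigma$, fixes $qh-d$ and commutes with $c^*$. By Theorem \ref{tm Torelli}, it is induced by a real involution $\psi$. Finally, $\psi^*(r)=-r+d=s$.
\end{proof}

\subsection{The choice of the period}

Only the classes of $L$ orthogonal to $\sigma_-$ give holomorphic translations. The next lemma allows us to choose $\sigma_-$ so that every coset of $K$ contains such a class.

\begin{lemma}\label{lm arithmetic}
Let $A$ be a free abelian group of finite rank and $\overline K$ a subgroup satisfying \eqref{eq Kbar}. The functionals $y\in\Hom(A,\QQ)$ with $y(\overline K)=y(A)$ are dense in $\Hom(A,\RR)$.
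\end{lemma}

\begin{proof}
By the elementary divisor theorem, $A$ has a basis $u_1,u_2,\dots$ such that $\overline K$ contains $u_1$ and $qu_2$, for some $q\geq1$. The condition on $y$ is invariant under multiplication by $\QQ^*$, so it suffices to approximate a functional $y_0$ with $y_0(u_1)=1$. Let $p>q$ be a prime. Choose $y\in\Hom(A,\ZZ)$ with $y(u_1)=p$, with $y(u_2)$ prime to $p$, and with $|y(u_i)-py_0(u_i)|\leq1$ for all $i$. Then $y(\overline K)=\ZZ=y(A)$, and $y/p$ tends to $y_0$ as $p\to\infty$.
\end{proof}

We can now prove the existence statement.

\begin{theorem}\label{tm existence}
For every $2\leq g\leq9$ there is a real projective K3 surface $X$ such that $X(\RR)\simeq\Sigma_g$ and the natural homomorphism
\[
\Aut(X)\longrightarrow\Mod^\pm(X(\RR))
\]
is surjective.
\end{theorem}

\begin{proof}
Let $V\subset S\otimes\RR$ be the orthogonal complement of $\langle e,d,h\rangle$. It contains the imaginary part of the period of $X_0$. The lattice $\langle e,d\rangle$ is unimodular, so its complement in $S$ maps isomorphically onto $L$. Hence the intersection form identifies $V$ with $\Hom(A,\RR)$. The class $r$ is not in the span of $e,d,h$, so it is not orthogonal to $V$. By Lemma \ref{lm arithmetic}, there are real deformations $X$, arbitrarily close to $X_0$, with
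\begin{equation}\label{eq period}
\sigma_-\in V,\qquad \sigma_-\cdot r>0,\qquad \sigma_-\cdot K=\sigma_-\cdot L .
\end{equation}
Such a surface belongs to $\Bb^+$. It is projective, since $h\in\Pic(X)$ and $h^2>0$. Let $\Gamma$ be the image of $\Aut(X)$ in $\Mod^\pm(X(\RR))$.

Let $v\in L$. By \eqref{eq period}, there is $\kappa\in K$ with $\sigma_-\cdot(v-\kappa)=0$. By Lemma \ref{lm translations}(1), the class $\rho(\tau(v))=\rho(\tau(v-\kappa))$ belongs to $\Gamma$. Since $\tau$ is surjective by Proposition \ref{pr family}, we get $\rho(\Theta)\subset\Gamma$.

The involution $\psi$ acts on the Kuranishi family of $X_0$. By \eqref{eq psi}, it fixes the points of the base whose period is orthogonal to $h$ and $d$. So it deforms continuously to an involution of $X$, still denoted by $\psi$, which is real by Theorem \ref{tm Torelli}.

On $X_0(\RR)$, the involution exchanges the connected regular fibre $r(\RR)$ and the curve $s(\RR)$, which $\pi$ maps diffeomorphically onto $\PP^1(\RR)$. As $X$ is close to $X_0$, these curves deform to a connected regular fibre and to a section curve $\gamma$ of $X(\RR)$. The first is isotopic to one of the $a_j$, and $\psi(a_j)$ is isotopic to $\gamma$. By \eqref{eq twists} and (M1), we obtain $D_\gamma\in\Gamma$. Proposition \ref{pr generation} now gives $\Mod(X(\RR))\subset\Gamma$.

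Finally $\psi^*\sigma=-\sigma$, so $\psi$ reverses the orientation of $X(\RR)$. Hence $\Gamma=\Mod^\pm(X(\RR))$.
\end{proof}

\section{Obstructions in genus at least ten}\label{sc obstructions}

We first treat the real K3 surfaces of the largest possible genus.

\begin{proposition}\label{pr spin}
Let $X$ be a real K3 surface and $\Sigma\subset X(\RR)$ an oriented component of genus $10$. There is a $3$-spin structure on $\Sigma$ which is invariant under all the elements of $\Aut(X)$ that preserve $\Sigma$ and its orientation.
\end{proposition}

\begin{proof}
Multiplication by $i$ identifies the normal bundle of $\Sigma$ with its tangent bundle, with the opposite orientation. So the normal bundle is naturally the cotangent bundle, and the class $[\Sigma]\in T$ has square $18$.

We apply Theorem \ref{tm Nikulin}. If $X(\RR)=\Sigma$, then $T\simeq\langle2\rangle$. Otherwise $X(\RR)=\Sigma\sqcup\Sigma_0$ and $T\simeq U$. In that case $[\Sigma]$ is orthogonal to the class $[\Sigma_0]$ of square $-2$, whose complement in $U$ is $\langle2\rangle$. In both cases $[\Sigma]$ is divisible by $3$.

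Let $\mathcal O(\Sigma)$ be the topological complex line bundle on $X$ associated with the oriented submanifold $\Sigma$. Its restriction to $\Sigma$ is the normal bundle. By the above, there is a line bundle $\mathcal N$ on $X$ with an isomorphism $\mathcal N^{\otimes3}\simeq\mathcal O(\Sigma)$. This pair is unique up to isomorphism, because $H^1(X,\ZZ/3)=0$. Its restriction to $\Sigma$ is a $3$-spin structure, and the invariance follows from the uniqueness.
\end{proof}

\begin{remark}
Donaldson's trick of hyperk\"ahler rotation (see \cite{DIK}) makes $c$ holomorphic. When $X(\RR)=\Sigma_{10}$, it turns the real locus into the ramification curve of a double plane, that is, a plane sextic. The above structure is then the root $\mathcal O(1)$ of the canonical bundle $\mathcal O(3)$, which is known to constrain the monodromy of plane sextics (see \cite{Salter}).
\end{remark}

\begin{theorem}\label{tm obstruction}
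Let $X$ be a real surface and $\Sigma\subset X(\RR)$ an orientable component of genus $g\geq10$. Let $\Gamma\subset\Mod(\Sigma)$ be the group of classes represented by birational diffeomorphisms preserving $\Sigma$ and its orientation. If $\Gamma$ contains a pseudo-Anosov class, then $g=10$ and $\Gamma$ preserves a $3$-spin structure. In particular, $\Gamma\neq\Mod(\Sigma)$ in all cases.
\end{theorem}

\begin{proof}
The class $[\Sigma]$ is $c$-invariant and has square $2g-2>0$. The class of a real ample divisor is anti-invariant and also has positive square. So $2p_g(X)+1=b^+(X)\geq2$, and $p_g(X)>0$.

Therefore $X$ has a unique minimal model $Y$. It is real, and the real birational self-maps of $X$ descend to $\Aut(Y)$. The morphism $X\to Y$ is a composition of blow-ups of real points and of conjugate pairs of points. Blowing up a real point makes its component non-orientable. So $\Sigma$ maps diffeomorphically onto a component of $Y(\RR)$.

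A diffeomorphism in a pseudo-Anosov class has positive topological entropy \cite[Expos\'e 10]{FLP}. So if $\Gamma$ contains such a class, $Y$ has an automorphism of positive entropy. By Cantat's theorem \cite{Cantat}, a non-rational minimal projective surface with such an automorphism is an abelian, a K3 or an Enriques surface. An Enriques surface has $p_g=0$, and the real components of an abelian surface are tori. So $Y$ is a K3 surface. Theorem \ref{tm Nikulin} gives $g=10$, and Proposition \ref{pr spin} gives the invariant $3$-spin structure. The last assertion follows from (M4).
\end{proof}

Putting the two theorems together, we obtain the classification.

\begin{corollary}
For an integer $g\geq0$, the following conditions are equivalent:
\begin{enumerate}
\item there is a real surface $X$ with $X(\RR)\simeq\Sigma_g$ on which every mapping class is represented by a biregular automorphism;
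\item there is a real surface $X$ with $X(\RR)\simeq\Sigma_g$ on which every mapping class is represented by a birational diffeomorphism;
\item $g\leq9$.
\end{enumerate}
\end{corollary}

\begin{proof}
After Theorems \ref{tm existence} and \ref{tm obstruction}, it remains to check the first condition for $g\leq1$. For $g=0$, a reflection of the real quadric sphere generates $\Mod^\pm(\Sigma_0)=\ZZ/2$. For $g=1$, take a real elliptic curve $E$ with connected real locus. The group $\mathrm{GL}_2(\ZZ)=\Mod^\pm(\Sigma_1)$ acts on $E\times E$ by real automorphisms, inducing its standard action on the real torus.
\end{proof}

\begin{remark}
We do not determine the largest possible image in genus ten. In particular, we do not know whether the full stabilizer of a $3$-spin structure occurs.
\end{remark}

\end{document}
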